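\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{deflemma}[definition]{Definition-Lemma}
\numberwithin{equation}{section}

\newcommand{\dC}{\mathbb C}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\dR}{\mathbb R}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{A global Torelli theorem for Brieskorn lattices\\ of singularities with round Newton polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a global Torelli theorem for Newton non-degenerate hypersurface singularities in any number of variables. Suppose that a Newton polyhedron is close to a large multiple of a strictly convex region, has no facet hugging a coordinate hyperplane, and satisfies two coprimality conditions. Then two non-degenerate germs with this polyhedron are right equivalent as soon as their Brieskorn lattices, with Milnor lattice and Seifert form, are isomorphic. No genericity is required of the coefficients. Up to rescaling, these polyhedra are dense among all Newton polyhedra.
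\end{abstract}

\tableofcontents

\section{Introduction}

The Brieskorn lattice \cite{Br} of an isolated hypersurface singularity $f$ records the asymptotic expansions of all integrals of holomorphic forms over vanishing cycles. Hertling conjectured in \cite{He1} that, together with the Milnor lattice and the Seifert form, it determines $f$ up to right equivalence within its $\mu$-homotopy class. Much of the theory of period maps for singularities has grown around this problem. Classifying spaces for Brieskorn lattices were constructed in \cite{He3}, and moduli spaces for singularities in \cite{He4,He5}. Hertling and Sevenheck \cite{HS} treat Brieskorn lattices as regular singular TERP-structures, compactify their classifying spaces, and prove extension theorems for period maps.

The local theory is well understood: following work of M.~Saito \cite{Sa3}, the period map was shown to be an immersion in \cite[theorem 12.8]{He4}. The global conjecture has been established for the singularities of modality at most two (see \cite{He1,He5,GH}), and there are global theorems for cubics in four variables and for Brieskorn--Pham singularities with pairwise coprime exponents \cite{He2}. In these cases the Hodge structure on the Milnor fibre is rigid or moves in a small classical period domain. The proofs rest on a precise knowledge of the automorphisms of the Milnor lattice, or on a classical Torelli theorem. Neither is available for a Newton polyhedron with large faces. The Hodge structure then contains the cohomology of arbitrary non-degenerate hypersurfaces of high degree in toric varieties, for which no global Torelli theorem is known in higher dimension.

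We show that the Torelli problem can nevertheless be solved for many such polyhedra, in every dimension. Our main result (theorem \ref{theoMain}) concerns Newton polyhedra $\Gamma$ which are round, that is, close to a large multiple of a strictly convex region, and which satisfy a thickness condition and two arithmetic conditions. It says that \emph{any two non-degenerate germs with Newton polyhedron $\Gamma$ and isomorphic Brieskorn lattices are right equivalent}. The face polynomials are arbitrary non-degenerate ones, and the terms above the Newton diagram are unrestricted. The hypotheses hold for a positive proportion of the lattice polyhedra in suitable open families, and every Newton polyhedron is a limit of rescaled polyhedra to which the theorem applies (theorem \ref{theoMany}).

The proof uses the part of the Brieskorn lattice which the mixed Hodge structure forgets. The integrals of a form $x^m\,dx/x$ receive a contribution from every facet $F$ of $\Gamma$, starting at an exponent $\nu_F(m)$ which is linear in $m$. The Hodge filtration sees only the smallest of these exponents. If the facets can be told apart by their monodromy eigenvalues, the Brieskorn lattice sees all of them, and together they determine $m$. An isomorphism of Brieskorn lattices is thus forced to respect the monomials of small degree. The linear relations among these monomials then reveal the face polynomials. Terms beyond the leading one were already used by Hertling for the bimodal series (see \cite{GH}), and the idea of recovering a polynomial from its Jacobian relations comes from Donagi \cite{Do}. Our computations on a single facet follow Kouchnirenko \cite{Ko} and Adolphson--Sperber \cite{AS}.

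The conjecture in full generality is not proved here. The method needs many facets and says nothing about quasihomogeneous singularities. Moreover, we compare only germs which are non-degenerate for the same polyhedron, and we do not claim that these exhaust a $\mu$-homotopy class.

The paper is organized as follows. Section \ref{secBasics} recalls what we need about Brieskorn lattices and states the results. Section \ref{secFacet} isolates the contribution of one facet and shows how it bounds the support of a form. In section \ref{secCentral} we recover the face polynomials far from the coordinate hyperplanes, and in section \ref{secBoundary} the remaining ones. Section \ref{secHigher} treats the terms above the Newton diagram and completes the proof. Examples are constructed in section \ref{secExamples}.

\medskip
\noindent\textbf{Terminology and Notations:}
We work in $n\geq2$ variables. Inequalities between vectors are meant coordinatewise. We write $\dR^n_+$ for the closed orthant, $\be_i$ for the unit vectors, $\one=\sum\be_i$ and $|m|=\sum|m_i|$.

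Differential forms are expanded in the basis $x^m\,dx_I/x_I$, and for $n$-forms the factor $dx_1/x_1\wedge\dots\wedge dx_n/x_n$ is omitted. A \emph{form}, without further qualification, is thus a formal series with exponents in $\dZ^n_{>0}$, and $x^{\one}$ stands for $dx_1\wedge\dots\wedge dx_n$.

For a linear form $\ell$ on $\dC^n$ let $\theta_\ell$ be the vector field with $\theta_\ell x^m=\ell(m)x^m$. A Laurent vector field is a finite sum $\Theta=\sum_a x^a\theta_{\ell_a}$. Its exponents are the $a$ with $\ell_a\neq0$, and $\dv\Theta:=\sum_a\ell_a(a)x^a$.

\section{Brieskorn lattices and Newton polyhedra}\label{secBasics}

We begin with the definitions and the known results that we use. We then state the two theorems, whose proofs occupy the rest of the paper.

Let $f:(\dC^n,0)\to(\dC,0)$ have an isolated singularity. On the Brieskorn lattice $\Omega^n/df\wedge d\Omega^{n-2}$ we have the operators $t[\omega]=[f\omega]$ and $z=\partial_t^{-1}$, where $z[d\eta]=[df\wedge\eta]$. They satisfy $[t,z]=z^2$. Let $L(f)$ be the $z$-adic completion of the Brieskorn lattice, and put $G(f)=L(f)[z^{-1}]$. We write $[\omega]_f$ if $f$ has to be specified.

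The space $G(f)$ is the completed direct sum of the generalized eigenspaces $C_\alpha$, $\alpha\in\dQ$, of $z^{-1}t$. Here $C_\alpha$ is identified with the generalized eigenspace of the monodromy for the eigenvalue $e^{-2\pi i\alpha}$ on the cohomology of the Milnor fibre. We put $V^\gamma=\prod_{\alpha\geq\gamma}C_\alpha$ and $V^\gamma L=V^\gamma\cap L$. An isomorphism of Milnor lattices which respects the Seifert forms will be called an \emph{isometry}. It commutes with the monodromy, so it induces a $z$-linear map $G(f)\to G(g)$ which respects each $C_\alpha$.

\begin{definition}
An isomorphism of Brieskorn lattices from $f$ to $g$ is an isometry $\delta$ with $\delta L(f)=L(g)$.
\end{definition}

In the language of \cite{HS}, this is an isomorphism of TERP-structures which respects the integral lattices.

A \emph{Newton polyhedron} $\Gamma\subset\dR^n_+$ is always assumed to have integral vertices and to meet all coordinate axes. By a \emph{facet} we mean a compact face of dimension $n-1$. For a facet $F$ let $\nu_F$ be the linear form which equals $1$ on $F$, and define the lattice distance $d_F$ by $\nu_F(\dZ^n)=d_F^{-1}\dZ$. Put $\nu=\min_F\nu_F$, so that $\Gamma=\{m\geq0\mid\nu(m)\geq1\}$. For a series or a differential form $\omega$, we denote by $\nu_F(\omega)$ and $\nu(\omega)$ the minima over its support.

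For a face $E$ let $f_E$ be the sum of the terms of $f$ with exponents in $E$. We write $\cN(\Gamma)$ for the set of germs with Newton polyhedron $\Gamma$ which are non-degenerate, that is, such that no $f_E$ with $E$ compact has a critical point in $(\dC^*)^n$. All these germs have the same finite Milnor number \cite{Ko}.

\begin{theorem}\label{theoKnown}
Let $f\in\cN(\Gamma)$ and $L=L(f)$.
\begin{enumerate}
\item \textup{(\cite{Sa1,VK})} $V^\gamma L=\{[\omega]\mid\nu(\omega)\geq\gamma\}$.
\item \textup{(\cite{Sa2}, \cite[chapter 10]{He4})} For the residue pairing on $L/zL=\Omega^n/df\wedge\Omega^{n-1}$, the orthogonal complement of $V^\gamma$ is $V^{>n-\gamma}$.
\item \textup{(\cite[chapter 10]{He4}, \cite[theorem 2.2]{He5})} Parallel transport along a path $f_s$ in $\cN(\Gamma)$ is an isometry. On each $C_\alpha$ it is the transport for the connection $\nabla_s[\omega]=[\partial_s\omega]-z^{-1}[(\partial_sf_s)\omega]$.
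\item \textup{(\cite{He3})} An isometry from $f$ to itself which preserves $\Gr_VL$ is an automorphism of an integral polarized mixed Hodge structure, and hence has finite order.
\end{enumerate}
\end{theorem}

Part 1.\ is often stated for $L/zL$. The version for $L$ follows by induction on $\gamma$, since $z$ raises both filtrations by one.

\begin{definition}\label{defAdm}
A \emph{profile} is a continuous function $\varrho$ on $\dR^n_+$ which is homogeneous of degree one, and positive and strictly concave on the simplex $|m|=1$. Let $Q>n$ be an integer, let $\varepsilon>0$, and put $U=\{m\mid m_i\geq|m|/Q\text{ for all }i\}$. A Newton polyhedron $\Gamma$ is called \emph{$(\varrho,Q,\varepsilon)$-admissible} if the following holds.
\begin{enumerate}
\item[\textup{(A1)}] There is $k>0$ with $|k\nu(m)-\varrho(m)|\leq\varepsilon|m|$ for all $m\geq0$.
\item[\textup{(A2)}] Each facet $F$ contains a real point $y_F\geq\varepsilon^{-1}\one$.
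\item[\textup{(A3)}] $\gcd(d_F,d_{F'})\leq Q$ for any two different facets.
\item[\textup{(A4)}] The differences of the vertices of $\Gamma$ lying in $U$ generate $\dZ^n$.
\end{enumerate}
\end{definition}

An example of a profile is $\varrho_0(m)=(\sum\sqrt{m_i})^2$. The following is our main result.

\begin{theorem}\label{theoMain}
For every profile $\varrho$ and every $Q>n$ there are $\varepsilon>0$ and $Q'$ with the following property. Let $\Gamma$ be $(\varrho,Q,\varepsilon)$-admissible, let $f,g\in\cN(\Gamma)$, and let $\delta$ be an isomorphism of Brieskorn lattices from $f$ to $g$. Then $f$ and $g$ are right equivalent. The right equivalence can be chosen so that, up to one global sign, it induces $\delta$ on all generalized eigenspaces of the monodromy whose eigenvalue has order greater than $Q'$.
\end{theorem}

\begin{theorem}\label{theoMany}
For all $\varrho$, $Q>n$ and $\varepsilon>0$ there are primitive vectors $w_1,\dots,w_r\in\dZ^n_{>0}$ and an open cone $D\subset\dR^r$ such that
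$$\Gamma(d)=\{m\geq0\mid\langle w_j,m\rangle\geq d_j\text{ for all }j\}$$
is a $(\varrho,Q,\varepsilon)$-admissible Newton polyhedron for a set of $d\in D\cap\dZ^r$ of positive density.
\end{theorem}

If $\nu_0$ is the function attached to an arbitrary Newton polyhedron, then $\nu_0+s\varrho_0$ is a profile for each $s>0$. Hence the rescaled polyhedra covered by theorem \ref{theoMain} are dense.

Until the end of section \ref{secHigher}, $\Gamma$ is admissible and $\varepsilon$ is sufficiently small. A \emph{constant} is a positive number depending only on $n,\varrho,Q$, and $c$ denotes various constants. The symbol $o(1)$ means a quantity which tends to $0$ with $\varepsilon$, uniformly in $\Gamma$. A facet is called \emph{central} if it meets $U$. We write $\mu_F$ for the coordinatewise minimum of the points of $F$.

\begin{lemma}\label{lemGeom}
\begin{enumerate}
\item We have $c|m|\leq k\nu(m)\leq|m|/c$ for $m\geq0$. Moreover $\nu_F(\one)\leq\varepsilon$, $k\geq c/\varepsilon$ and $d_F\geq ck$.
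\item Each facet has diameter $o(k)$, and $\nu_F(\mu_F)=1-o(1)$.
\item All points of central facets are $\geq ck\one$. There are at least two central facets, and any two are joined by a chain of central facets in which neighbours share a vertex.
\item There are a constant $\chi$ and a point $p\geq ck\one$ with $\nu(p)=1-\chi+o(1)$ such that every facet with $\nu_F(p)<1$ is central.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1.\ follows from (A1) and (A2). We have $\varrho(a+b)>\varrho(a)+\varrho(b)$ unless $a$ and $b$ are proportional, whereas $\nu$ is additive on the cone over $F$. By compactness $F$ has diameter $o(k)$. Therefore $1\geq\nu_F(\mu_F)\geq\nu(\mu_F)=1-o(1)$. Part 3.\ follows from 2., because the cones over the central facets cover $U$.

For 4., let $p_0$ be the multiple of $\one$ with $\varrho(p_0)=1$. It lies in the interior of $U$. By compactness there are constants $\chi<1$ and $c$ such that $\varrho((1-\chi)p_0+w)\geq2+c$ for all $w\notin U$ with $\varrho(w)=1$. Put $p=(1-\chi)kp_0$. If $\nu_F(p)<1$ and $v\in F$, then $\nu(p+v)<2$, so $v\in U$.
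\end{proof}

\begin{lemma}\label{lemSieve}
Given constants $c$ and $N$, the following holds for all large $d$. If a residue class with modulus at most $N$ contains an integer prime to $d$, then it contains one in every interval of length $cd$.
\end{lemma}

\begin{proof}
By inclusion and exclusion there are at least $c\varphi(d)/N-2^{j}$ such integers, where $\varphi$ is Euler's function and $j$ is the number of prime factors of $d$.
\end{proof}

In particular, an interval of constant length contains a reduced fraction with any sufficiently large denominator. An isometry is defined over $\dQ$. So if it is the identity on $C_\alpha$ for one $\alpha$ with a given denominator, then the same holds for all $\alpha$ with this denominator.

\section{The contribution of a facet}\label{secFacet}

In this section we describe the part of $G(f)$ which belongs to a single facet. The main result is proposition \ref{propSupport}, which converts vanishing orders of periods into a bound on the support of a form.

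A rational number is called \emph{generic} if its denominator exceeds $Q$. All rational numbers in $(0,1/Q)$ are generic. By (A3), for generic $\alpha$ there is at most one facet with $d_F\alpha\in\dZ$, and we then say that $\alpha$ \emph{belongs} to $F$.

\begin{deflemma}\label{lemPi}
Let $F$ be a facet and let $f$ be an isolated singularity with support in $\Gamma$. Put
$$M_F(f)=\dC[x^{\pm1},z^{\pm1}]\,\big/\,\big\langle z\ell(m)x^m-x^m\theta_\ell f_F\big\rangle_{\dC[z^{\pm1}]},$$
where $m$ runs through $\dZ^n$ and $\ell$ through the linear forms. This module is graded by giving $z^jx^m$ the weight $j+\nu_F(m)$. The formula
$$\pi_F^f[\omega]=\omega\,e^{-(f-f_F)/z}$$
defines a $z$-linear map from $G(f)$ to the completion of $M_F(f)$, with the following properties.
\begin{enumerate}
\item It sends $C_\alpha$ to the part of weight $\alpha$.
\item If $\Phi$ is a coordinate change such that $\Phi^*-\id$ strictly raises $\nu_F$, then $\pi_F^{f\circ\Phi}[\Phi^*\omega]=\pi_F^f[\omega]$.
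\item Let $f,g\in\cN(\Gamma)$ and $r\in\dC$. There is an isometry $\iota$ from $f$ to $g$ such that, for each facet with $f_F=e^{2\pi ir}g_F$, the maps $\pi_F$ transform $\iota$ into the substitution $x^m\mapsto e^{-2\pi ir\nu_F(m)}x^m$.
\end{enumerate}
\end{deflemma}

\begin{proof}
The module $M_F(f)$ is the top cohomology of the Laurent de Rham complex with differential $zd-df_F\wedge$. Multiplication by the exponential transforms $zd-df\wedge$ into this differential, and $t$ into $z^2\partial_z+f_F$. The relation with $\ell=\nu_F$ reads $z^{-1}f_Fx^m=\nu_F(m)x^m$. Hence $z^{-1}t$ acts by the weight, which gives 1.

In 2., $\Phi^*$ is the exponential of a formal vector field of positive weight. By Cartan's formula, $\Phi^*(\omega e^{-f/z})-\omega e^{-f/z}$ is exact in the completed complex.

For 3., transport first along $f_s=e^{-2\pi irs}f$, $0\leq s\leq1$. Then continue to $g$ in the complex line through $f_1$ and $g$, avoiding the finitely many members outside $\cN(\Gamma)$. The maps $\pi_F$ transform $\nabla_s$ into $\partial_s-z^{-1}\partial_s(f_s)_F$. The sections $e^{-2\pi irs\nu_F(m)}x^m$ are flat on the first path, and the sections $x^m$ are flat on the second.
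\end{proof}

The codimension one faces of the cone $\sigma=\dR_+F$ are called \emph{walls}. A \emph{boundary wall} lies in a hyperplane $m_i=0$. Any other wall is shared with the cone over a second facet, so the lattice points in its linear span have non-generic weight.

\begin{lemma}\label{lemKoszul}
Let $f\in\cN(\Gamma)$, $q\in\dR^n$ and $0\leq s<1$.
\begin{enumerate}
\item If $\Theta$ has its exponents in $q+sF$ and $\Theta f_F=0$, then $\Theta=0$.
\item Suppose that $\nu_F(q)+s$ is generic and that $q_i\leq0$ for each boundary wall $m_i=0$. Let $\phi$ and $\phi'$ be Laurent polynomials supported in $q+sF$ and $q+(1+s)F$, with $\phi+z^{-1}\phi'=0$ in $M_F(f)$. Then $\phi'=\Theta f_F$ and $\phi=-\dv\Theta$ for some $\Theta$ with exponents in $q+sF$. In particular, $\phi'=0$ implies $\phi=0$.
\item Suppose that $\alpha=\nu_F(q)+n$ is generic and that $q_i>0$ for each boundary wall $m_i=0$. Then every $z^jx^m$ of weight $\alpha$ with $m>0$ is, in $M_F(f)$, a linear combination of monomials with exponents in $q+nF$.
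\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_q$ be the span of the monomials with exponent $m\in q+\sigma$, graded by the \emph{level} $\nu_F(m-q)$. Choose a rational $q'$ with $q\in q'+\sigma$ and $A_{q'}=A_q$. Translation by $-q'$ makes $A_q$ a direct summand of the $A_0$-module $\dC[\sigma\cap N^{-1}\dZ^n]$ for a suitable $N$. This ring is finite over $A_0$ and Cohen--Macaulay, and its canonical module lives in positive degrees \cite[theorem 6.3.5]{BH}. By non-degeneracy, the $x_i\partial_if_F$ form a system of parameters of $A_0$ of degree one. So they form a regular sequence on $A_q$, and the quotient lives in levels $<n$. All their syzygies are Koszul relations, which gives 1.

For generic $\alpha$ let $K$ be the part of the Laurent de Rham complex which computes weight $\alpha$ in $M_F(f)$. Its monomials satisfy $\nu_F(m)\in\alpha+\dZ$. Let $\lambda_W$ be the primitive inner normals of the walls. For integers $b_W$, the inequalities $\lambda_W(m)\geq b_W$ define a subcomplex of $K$. If one $b_W$ is lowered by one, the quotient of the new complex by the old has the differential $zd-df_{F\cap W}\wedge$. Contraction with $\theta_{\lambda_W}$ shows that multiplication by $z(b_W-1)$ is null-homotopic on it. So the quotient is acyclic if $b_W\neq1$. If $b_W=1$ and $W$ is not a boundary wall, the quotient is zero, as $\alpha$ is generic.

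Let $K_q\subset K$ be the subcomplex with exponents in $q+\sigma$. In the situation of 2., we conclude that $K_q\to K$ is a quasi-isomorphism. Thus $\phi+z^{-1}\phi'=(zd-df_F\wedge)\eta$ with $\eta\in K_q$. If the top level of $\eta$ exceeds $s$, then its top part is killed by $df_F\wedge$. It is then divisible by $df_F$ and can be removed by adding a coboundary to $\eta$. So we may take $\eta$ of level $s$, which is the assertion.

In the situation of 3., $K_q$ is quasi-isomorphic to a larger complex which has $b_W=1$ on the boundary walls and contains $z^jx^m$. The space $H^n(K_q)$ is spanned by monomials of level $<n$. The defining relations of $M_F(f)$ express each monomial of $K_q^n$ by monomials of the next level, so those of level $n$ span.
\end{proof}

\begin{lemma}\label{lemInj}
Let $f\in\cN(\Gamma)$.
\begin{enumerate}
\item If $\eta$ is a holomorphic $(n-1)$-form with $\nu(df\wedge\eta)\geq\gamma$, then $df\wedge\eta=df\wedge\eta'$ with $\eta'$ holomorphic and $\nu(\eta')\geq\gamma-1$.
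\item Let $\alpha$ be generic. If $\alpha$ belongs to $F$, then $\pi_F$ is injective on $C_\alpha$. If it belongs to no facet, then $C_\alpha=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega^\bullet(\log)$ be the complex of forms with logarithmic poles along the coordinate hyperplanes, with differential $df\wedge$. Let $\Gr$ refer to the filtration by $\nu$. By \cite[\S2]{Ko}, $\Gr\Omega^\bullet(\log)$ has no cohomology in degrees $<n$. We claim the same for $\Gr(\Omega^\bullet(\log)/\Omega^\bullet)$ and $\Gr\Omega^\bullet$. Filter the first of these by the number $j\geq1$ of poles. The subquotients are the complexes $\Gr\Omega^{\bullet-j}$ of the restrictions of $f$ to the coordinate subspaces of codimension $j$. The claim follows by induction on $n$ and the long exact sequence. It implies 1., by removing leading terms of $\eta$ one after the other.

By theorem \ref{theoKnown}, 1., an element of $C_\alpha$ is the leading term of some $z^j[\phi]$, where all exponents of the form $\phi$ satisfy $\nu(m)=\alpha-j$. If $\phi\neq0$, then $\alpha$ belongs to a facet $F$. The lattice points of $\dR^n_+$ with $\nu(m)\in\alpha+\dZ$ then lie in the cone over $F$ and in no other such cone.

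Let $K'\subset K_0$ be the subcomplex of holomorphic forms. After grading by the level, $K_0/K'$ becomes a direct summand of $\Gr(\Omega^\bullet(\log)/\Omega^\bullet)$. So $H^n(K')$ injects into $H^n(K_0)=H^n(K)$. If $\phi$ vanishes in $M_F(f)$, we therefore have $z^j\phi=(zd-df_F\wedge)\eta$ with $\eta\in K'$. Then $z^j[\phi]=[d(f-f_F)\wedge\eta]$ lies in $V^{>\alpha}$.
\end{proof}

From now on we regard $C_\alpha$ as a subspace of $M_F(f)$ when $\alpha$ is generic and belongs to $F$. A form $\phi$ which is homogeneous of weight $\alpha$ for $\nu_F$ then represents the component of $[\phi]$ in $C_\alpha$.

\begin{proposition}\label{propSupport}
Let $g\in\cN(\Gamma)$, $\tau\in\dR^n$ with $\tau\leq0$, and $0<s\leq1/Q$. Let $\omega$ be a form such that, for every facet $F$, $\pi^g_F[\omega]$ has no terms of weight $<\nu_F(\tau)+s$. Then $\supp\omega\subset\tau+s\Gamma$.
\end{proposition}

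\begin{proof}
Suppose that the minimum $s'$ of $\nu_F(m-\tau)$, taken over all facets $F$ and all $m\in\supp\omega$, is smaller than $s$. Choose $F$ which attains it. The $\nu_F$-leading part of $\omega$ is supported in $\tau+s'F$. Its weight $\nu_F(\tau)+s'$ lies in $(0,1/Q)$. By lemma \ref{lemKoszul}, 2., it is non-zero in $M_F(g)$, contrary to the hypothesis.
\end{proof}

\section{Central facets}\label{secCentral}

We now start the proof of theorem \ref{theoMain}. Whenever $f$ or $g$ is composed with a coordinate change, $\delta$ is changed accordingly. For $m\in\dZ^n_{>0}$ choose a form $T_m$ with $\delta[x^m]_f=[T_m]_g$. Since $\delta$ respects the spaces $C_\alpha$, lemma \ref{lemInj}, 2., gives for every facet $F$:
\begin{equation}\label{eqTriang}
\pi_F^g[T_m]\text{ has no terms of generic weight }<\nu_F(m).
\end{equation}
By lemma \ref{lemGeom} there is a cube $R=(0,ck)^n$ such that $Qm<y$ for all $m\in R$ and all points $y$ of central facets. For central $F$ we have $\nu_F(R)\subset(0,1/Q)$, and there are no boundary walls.

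\begin{lemma}\label{lemMonomials}
There are numbers $c_m\in\dC^*$, $m\in R\cap\dZ^n$, such that for every central facet $F$ the map $\delta$ sends $x^m\in M_F(f)$ to $c_mx^m\in M_F(g)$.
\end{lemma}

\begin{proof}
Let $y\in F$ and $\tau=m-y/Q$. Every facet $F'$ satisfies $\nu_{F'}(\tau)+1/Q\leq\nu_{F'}(m)$. So \eqref{eqTriang} and proposition \ref{propSupport} give $\supp T_m\subset m+(\Gamma-y)/Q$. If $m'\in\supp T_m$ and $\nu_F(m')\leq\nu_F(m)$, then $y+Q(m'-m)\in F$. This holds for all $y\in F$, so $m'=m$.

We can therefore take for $c_m$ the coefficient of $x^m$ in $T_m$, which does not depend on $F$. It is non-zero, because $x^m\neq0$ in $M_F(f)$ by lemma \ref{lemKoszul}, 2.
\end{proof}

\begin{proposition}\label{propCentral}
There is a constant $h_0\leq1/Q$ such that the following holds after composing $f$ with a diagonal linear map and possibly changing the sign of $\delta$. For every central facet $F$ we have $f_F=g_F$, and $\pi_F^g\circ\delta=\pi_F^f$ in all weights in $(0,h_0)$.
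\end{proposition}

\begin{proof}
Write $f=\sum a_vx^v$ and $g=\sum b_vx^v$. The cones over the central facets keep a constant angle from the coordinate hyperplanes. So there is a ball $B$ of radius $ck$ such that the concentric ball $B_3$ of triple radius lies in $R$ and meets none of these cones. Define $B_2$ and $B_{1/2}$ in the same way.

\medskip
\textbf{First part: one facet.}
Let $F$ be central and let $a\in\dZ^n$ be such that $a+F$ meets $B_2$. Then $a+F\subset R$, so $\nu_F(a)$ is generic and negative. Moreover $-a\notin\sigma$, since otherwise $a+F$ would meet $\sigma$. Hence $\dR a\cap\sigma=\{0\}$.

If $\ell(a)=0$, then $x^a\theta_\ell f_F=0$ in $M_F(f)$. By lemma \ref{lemMonomials}, $\sum_{v\in F}\ell(v)a_vc_{a+v}x^{a+v}$ vanishes in $M_F(g)$. By lemma \ref{lemKoszul} with $q=a$ and $s=0$, this polynomial equals $x^a\theta_{\ell'}g_F$ for a unique $\ell'$, and $\ell'(a)=0$. The transpose $A$ of $\ell\mapsto\ell'$ is an endomorphism of $\dC^n/\dC a$ with
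$$b_v\,A\bar v=a_vc_{a+v}\,\bar v\qquad\text{for all }v\in F\cap\dZ^n.$$
In particular, the classes $\bar v$ of the vertices are eigenvectors.

Suppose that $A$ is not scalar. Then the vertices split into two non-empty sets $S_1,S_2$ whose images span complementary subspaces of $\dR^n/\dR a$. Take a linear form which vanishes on $a$ and is positive on $F$, and compose it with the two projections. This shows that each $S_i$ lies in a wall. Since $S_1\cup S_2$ spans $\dR^n$, a dimension count shows that $a$ lies in the span of one $S_i$. This is impossible, as $\nu_F(a)$ is generic. So $A$ is a scalar $\lambda_a$, and
\begin{equation}\label{eqRatio}
\lambda_ab_v=a_vc_{a+v}\qquad\text{for all }v\in F\cap\dZ^n.
\end{equation}

\medskip
\textbf{Second part: comparison of the facets.}
Call $u=v'-v$ a \emph{step} if $v$ and $v'$ are vertices of one central facet. By \eqref{eqRatio}, the quotient $c_{m+u}/c_m$ does not depend on $m\in B_2\cap\dZ^n$. The steps have length $o(k)$, and they generate $\dZ^n$ by (A4) and lemma \ref{lemGeom}, 3. By the Steinitz lemma \cite{GS}, any finite family of vectors of length at most $l$ can be ordered so that the partial sums stay within distance $2nl$ of the segment from $0$ to the total sum. Hence every relation among steps is realized by a closed path in $B_2$, and any two lattice points of $B$ are joined by a path of steps in $B_2$.

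It follows that $c_m=\kappa\,\vartheta^m$ on $B\cap\dZ^n$ for some $\kappa\in\dC^*$ and $\vartheta\in(\dC^*)^n$. After replacing $f$ by $f(\vartheta x)$ we have $c_m=\kappa$ there. By \eqref{eqRatio}, $f_F$ is now proportional to $g_F$ for each central $F$. The factor, say $e^{2\pi ir}$, is independent of $F$ by lemma \ref{lemGeom}, 3.

\medskip
\textbf{Third part: the integral structure.}
Let $\iota$ be as in lemma \ref{lemPi}, 3., and put $\psi=\iota^{-1}\delta$. Fix a central facet $F$ and put $d=d_F$ and $\zeta=e^{2\pi i/d}$. The interval $I=\nu_F(B_{1/2})$ has length at least $c$. For $\alpha=j/d\in I$, the slice $B\cap\{\nu_F=\alpha\}$ contains a translate of $nF$, and hence a lattice point. So $C_\alpha\neq0$, and by lemma \ref{lemKoszul}, 3., it is spanned by monomials with exponents in $B$. Thus $\psi$ acts on $C_\alpha$ by the scalar
$$\epsilon_j=\kappa\,e^{2\pi irj/d}.$$
As $\psi$ is an isometry, $\epsilon_j$ is an algebraic integer in $\dQ(\zeta)$ with $\epsilon_j\bar\epsilon_j=1$, hence a root of unity. Moreover, a Galois automorphism which sends $\zeta^j$ to $\zeta^{j'}$ sends $\epsilon_j$ to $\epsilon_{j'}$.

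Comparing consecutive $j$, we see that $e^{2\pi ir/d}$ and $\kappa$ are roots of unity in $\dQ(\zeta)$. So $e^{2\pi ir/d}=\pm\zeta^b$ with $b\in\dZ$, where the minus sign is needed only for odd $d$. The same argument for a second central facet $F'$ gives $\kappa\in\dQ(e^{2\pi i/d_0})$, where $d_0=\gcd(d,d_{F'})\leq Q$.

We now choose $j,j'\in dI$ prime to $d$ by lemma \ref{lemSieve}. The automorphism $\zeta^j\mapsto\zeta^{j'}$ sends $(\pm1)^j\kappa$ to $(\pm1)^{j'}\kappa$. If $d$ is odd, we can take $j\equiv j'$ modulo $d_0$ with opposite parities, which excludes the minus sign. So $r\in\dZ$. Letting $j'$ run through all invertible classes modulo $d_0$, we find $\kappa\in\dQ$, that is, $\kappa=\pm1$.

Thus $f_F=g_F$, and we may take $r=0$ and $\kappa=1$. Then $\psi$ is the identity on $C_\alpha$ for all $\alpha\in I$ belonging to $F$. By the remark after lemma \ref{lemSieve}, the same holds for all $\alpha$ belonging to $F$ whose denominator exceeds a constant $1/h_0\geq Q$.
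\end{proof}

\section{Facets near the boundary}\label{secBoundary}

Lemma \ref{lemMonomials} cannot be expected near the coordinate hyperplanes, where non-linear coordinate changes may preserve $\Gamma$ and alter the face polynomials. We show here that the central facets already determine the coordinate change which is needed.

\begin{proposition}\label{propLow}
There is a constant $h\leq1/Q$ such that, after suitable coordinate changes, $f$ and $g$ lie in $\cN(\Gamma)$, agree on at least one facet, and satisfy
\begin{equation}\label{eqLow}
\delta[\omega]_f\equiv[\omega]_g\mod V^h\qquad\text{for all forms }\omega.
\end{equation}
\end{proposition}

\begin{proof}
Take $p$ from lemma \ref{lemGeom}, 4., and put $\chi_F=\max(0,1-\nu_F(p))$. Call $F$ \emph{visible} if $\chi_F>0$. Visible facets exist and are central. Let $\cG$ be the set of coordinate changes $\Phi$ with
$$\nu_F(\Phi^*x_i-x_i)\geq\nu_F(x_i)$$
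for all $i$ and $F$, the inequality being strict for visible $F$. This is a group and also an affine space.

We keep $g$ fixed and modify $f$ by elements of $\cG$. This may destroy the non-degeneracy of $f$. But it preserves the inclusion $\supp f\subset\Gamma$ and the property \eqref{eqTriang}. By lemma \ref{lemPi}, 2., it also preserves the conclusion of proposition \ref{propCentral} for the visible facets.

Put $\beta_0=h_0/2$ and $E_m=T_m-x^m$. Let $\beta\in[0,\beta_0]$ be such that
\begin{equation}\label{eqBeta}
\nu_F(f-g)\geq1+\beta\chi_F\qquad\text{for all }F.
\end{equation}
For visible $F$ we have, in weights $<h_0$,
\begin{equation}\label{eqE}
\pi^g_F[E_m]=x^m\big(e^{-(f-g)/z}-1\big)e^{-(g-g_F)/z}.
\end{equation}
Together with \eqref{eqTriang}, this shows for every $F$ that $\pi^g_F[E_m]$ has no terms of weight $<\min(h_0,\nu_F(m)+\beta\chi_F)$. Let $y\in\Gamma$ and $s\in[0,\beta_0]$ with $\beta+s>0$. Proposition \ref{propSupport} yields
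\begin{equation}\label{eqSuppE}
\supp E_m\subset\tau+(\beta+s)\Gamma\qquad\text{if }\ \tau:=m-\beta p-sy\leq0.
\end{equation}
For $m\in\{1,2\}^n$ we can take $y=y_F$ and $s=\beta_0$, by (A2). Doing so for $\beta$, and also for $0$ in place of $\beta$, we obtain
\begin{equation}\label{eqOrdE}
\nu_F(E_m)\geq\nu_F(m)+\beta\chi_F\qquad\text{for all }F\text{ and all }m\in\{1,2\}^n.
\end{equation}

\medskip
\textbf{Claim:} {\it We can achieve \eqref{eqBeta} with $\beta=\beta_0$.}

\medskip
Take $\beta$ maximal. It is positive, and we suppose that $\beta<\beta_0$. Let $F$ be visible and let $\xi_F$ be the part of $f-g$ of weight $1+\beta\chi_F$. Every exponent $v$ of $f-g$ satisfies $\nu(v+\beta p)\geq1+\beta$, so $\xi_F$ is supported in $(1+\beta)F-\beta p$. For $m\in\{1,2\}^n$ let $E_{m,F}$ be the part of $E_m$ of weight $\nu_F(m)+\beta\chi_F$. By \eqref{eqE}, we have $E_{m,F}+z^{-1}x^m\xi_F=0$ in $M_F(g)$.

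In view of \eqref{eqSuppE}, lemma \ref{lemKoszul}, 2., applies with $q=m-\beta p-\beta_0y_F$ and with $\beta+\beta_0$ in place of $s$. It gives a Laurent vector field $\Theta_F=\sum x^a\theta_{\ell_a}$ with
$$\xi_F=\Theta_Fg_F,\qquad E_{m,F}=-\dv(x^m\Theta_F).$$
The exponents of $\Theta_F$ lie in a translate of $(\beta+\beta_0)F$ which is independent of $m$. By lemma \ref{lemKoszul}, 1., $\Theta_F$ is independent of $m$.

Thus, whenever $\nu_F(a)=\beta\chi_F$, the coefficient of $x^{a+m}$ in $E_m$ is $-\ell_a(a+m)$ for all $m\in\{1,2\}^n$. These values determine $\ell_a$. This has three consequences.
\begin{enumerate}
\item The $\Theta_F$ are the parts of weight $\beta\chi_F$ of a single field $\Theta=\sum x^a\theta_{\ell_a}$, where $a$ runs through the exponents of all $\Theta_F$.
\item By \eqref{eqOrdE}, each exponent of $\Theta$ satisfies $\nu_{F'}(a)\geq\beta\chi_{F'}$ for all facets $F'$.
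\item $\Theta$ is holomorphic. Indeed, $\ell_a(a+m)=0$ unless $a+m>0$. So $a_i\leq-2$ forces $\ell_a=0$, and $a_i=-1$ forces $\theta_{\ell_a}\in\dC x_i\partial_i$.
\end{enumerate}
Therefore $\exp(-\Theta)\in\cG$. Replacing $f$ by $f\circ\exp(-\Theta)$ removes all the $\xi_F$ and increases the maximal $\beta$. The possible maximal values lie in a finite set, so the claim follows.

\medskip
Now use \eqref{eqSuppE} with $\beta=\beta_0$ and $s=0$. If $m\leq\beta_0p$, then each exponent $m'$ of $E_m$ satisfies $\nu(m'+\beta_0p)\geq\beta_0$. On the other hand $\nu(\beta_0p)=\beta_0(1-\chi)+o(1)$. By (A1) and the continuity of $\varrho$, this forces $|m'|\geq ck$. If $m\not\leq\beta_0p$, then $|m|\geq ck$. For a suitable constant $h$ we get $[E_m]_g\in V^h$ in the first case, and $[x^m]_f,[x^m]_g\in V^h$ in the second. This proves \eqref{eqLow}.

It remains to restore non-degeneracy. We have $f\circ\Phi\in\cN(\Gamma)$ for some $\Phi\in\cG$. For all but finitely many $\Psi$ on the line through $\id$ and $\Phi$, both $f\circ\Psi$ and $g\circ\Psi$ lie in $\cN(\Gamma)$. This simultaneous change affects neither \eqref{eqLow} nor the visible face polynomials.
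\end{proof}

\begin{proposition}\label{propPrincipal}
In the situation of proposition \ref{propLow} we have $f_F=g_F$ for all facets $F$.
\end{proposition}

\begin{proof}
Let $a\in-\mu_F+\{1,2,3\}^n$. Then $a+F$ lies in the open orthant, and its weight is $o(1)$ by lemma \ref{lemGeom}. If $\ell(a)=0$, then $x^a\theta_\ell f_F$ is a form which vanishes in $M_F(f)$. By \eqref{eqLow} and lemma \ref{lemInj}, 2., it vanishes in $M_F(g)$ as well.

We apply lemma \ref{lemKoszul}, 2., with $q=a-y_F/4$ and $s=1/4$. This is allowed by (A2), because $a_i\leq3$ for a boundary wall $m_i=0$. We get a field $\Theta_\ell$ with exponents in $(F-y_F)/4$ such that
$$\theta_\ell f_F=\Theta_\ell\,g_F,\qquad\dv(x^a\Theta_\ell)=0.$$
By lemma \ref{lemKoszul}, 1., the first equation determines $\Theta_\ell$. The hyperplanes $\{\ell\mid\ell(a)=0\}$ span the space of linear forms, so $\ell\mapsto\Theta_\ell$ extends to a linear map on that space. Write $\Theta_\ell=\sum_ux^u\theta_{\ell\circ A_u}$ with endomorphisms $A_u$ of $\dC^n$.

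The second equation says that $A_u(a+u)\wedge a=0$. This is a quadratic condition on $a$ which holds on a grid with three values in each coordinate, so it holds identically. Its quadratic part shows that $A_u$ is scalar. Its linear part then shows that $A_u=0$ for $u\neq0$. Hence $f_F$ is proportional to $g_F$. Facets with a common vertex have the same factor, and the factor is $1$ for one facet.
\end{proof}

\section{Terms above the Newton diagram}\label{secHigher}

We have reached the situation where \eqref{eqLow} holds and $\xi=g-f$ satisfies $\nu(\xi)>1$. In this section we remove $\xi$. The difficulty is that we do not control $\delta$ on the eigenspaces of small order. We get around it by averaging.

Write $L=L(f)$ and $[\omega]=[\omega]_f$. By theorem \ref{theoKnown}, 3., parallel transport along the segment from $g$ to $f$ is the isometry
$$\iota[\omega]_g=[\omega e^{-\xi/z}]=\sum_{j\geq0}\frac{(-z)^{-j}}{j!}[\xi^j\omega].$$
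Put $\psi=\iota\delta$. Since $\psi L=\iota L(g)$ has the same leading terms as $L$, the isometry $\psi$ has finite order. As in lemma \ref{lemPi}, 2., Cartan's formula shows that $\psi$ does not change if $g$ is composed with a coordinate change $\Phi$ such that $\Phi^*-\id$ strictly raises all $\nu_F$.

\begin{lemma}\label{lemStart}
There are constants $Q'$ and $\beta_1\leq1/Q'$ with the following properties, where $\Sigma$ denotes the set of rational numbers with denominator at most $Q'$.
\begin{enumerate}
\item $\psi$ is the identity on $C_\alpha$ for all $\alpha\notin\Sigma$.
\item $\nu(\xi)\geq1+\beta_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha\in[h/2,h)$ belong to $F$. By \eqref{eqLow}, $\psi$ fixes all $x^m\in M_F(f)$ with $m>0$ and $\nu_F(m)=\alpha$. By lemma \ref{lemGeom}, 2., there is $b>0$ such that $q=b\one-n\mu_F$ satisfies $\nu_F(q)+n=\alpha$. The set $q+nF$ lies in the open orthant, and $q_i=b$ for each boundary wall $m_i=0$. By lemma \ref{lemKoszul}, 3., the monomials just mentioned span $C_\alpha$. So $\psi$ is the identity on $C_\alpha$ for all $\alpha\in[h/2,h)$, and 1.\ follows from the remark after lemma \ref{lemSieve}.

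Put $\beta_1=\frac12\min(h,1/Q')$. By 1.\ and \eqref{eqLow}, we have $[\omega e^{-\xi/z}]\equiv[\omega]$ modulo $V^{2\beta_1}$ for all forms $\omega$. Suppose that $\nu(\xi)=\nu_F(\xi)=1+\beta$ with $\beta<\beta_1$. The $\nu_F$-leading part $\xi_F$ of $\xi$ is supported in $(1+\beta)F$, and $x^m\xi_F=0$ in $M_F(f)$ for all $m\in\{1,2\}^n$. Apply lemma \ref{lemKoszul} with $q=m-y_F/4$ and $s=\beta+1/4$. It gives $\xi_F=\Theta f_F$, with $\Theta$ independent of $m$ and $\dv(x^m\Theta)=0$ for all these $m$. This forces $\Theta=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lemStep}
If $\nu(\xi)\geq1+\beta$ with $\beta\geq\beta_1$, then $[\xi x^{\one}]\in zL+V^{1+\beta+\beta_1/2}$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the average of the powers of $\psi$. By theorem \ref{theoKnown}, 1., we have
$$\psi(V^\gamma L)=\iota(V^\gamma L(g))\subset V^\gamma L+V^{\gamma+\beta}.$$
So the right hand side is stable under $\psi$, and
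\begin{equation}\label{eqPi}
\Pi(V^\gamma L)\subset V^\gamma L+V^{\gamma+\beta}\qquad\text{for all }\gamma.
\end{equation}

Let $m>0$. By \eqref{eqPi} there is a form $\omega$ with $[\omega]\equiv\Pi[x^m]$ modulo $V^\beta$. Since $\Pi[x^m]\equiv[x^m]$ modulo $V^{\beta_1}$, we can choose it with $\nu(\omega-x^m)\geq\beta_1$. We have $\psi[\omega]\equiv[\omega]\equiv\iota[\omega]_g$ modulo $V^\beta$. So $\psi^{-1}\iota[\omega]_g-[\omega]$ lies in $V^\beta L$. Its image under $\Pi$ lies in $L+V^{2\beta}$ by \eqref{eqPi}. This image equals $\Pi(\iota[\omega]_g-[\omega])$, which is congruent to $-z^{-1}\Pi[\xi x^m]$ modulo $V^{\beta+\beta_1}$. Hence
\begin{equation}\label{eqPiXi}
\Pi[\xi x^m]\in zL+V^{1+\beta+\beta_1}.
\end{equation}

Let $\gamma(m)\leq\infty$ be the $V$-order of the class of $\xi x^m$ in $L/zL$. We claim that
\begin{equation}\label{eqDich}
\gamma(m)\in\Sigma\qquad\text{or}\qquad\gamma(m)\geq1+\beta+\beta_1.
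\end{equation}
Write $[\xi x^m]=u+zu'$ with $u\in V^{\gamma(m)}L$ and $u'\in V^\beta L$. By \eqref{eqPi} and \eqref{eqPiXi}, $\Pi u$ lies in $zL+V^{1+\beta+\beta_1}$. If \eqref{eqDich} failed, then $\Pi u$ and $u$ would have the same component in $C_{\gamma(m)}$. We would get $u\in zL+V^{>\gamma(m)}$, contrary to the definition of $\gamma(m)$.

Suppose now that $\gamma=\gamma(\one)<1+\beta+\beta_1/2$. Then $\gamma\in\Sigma$. By theorem \ref{theoKnown}, 1.\ and 2., there is $m'>0$ with $\nu(m')=n-\gamma$ such that the residue pairing of $\xi x^{\one}$ and $x^{m'}$ is non-zero. As $\nu(m')\in\Sigma$ and $0<\nu(\one)\leq\varepsilon$, we have $m'\neq\one$. So $m'-\be_i>0$ for some $i$. The pairing of $\xi x^{\one+\be_i}$ and $x^{m'-\be_i}$ is the same non-zero number. Therefore
$$\gamma<\gamma(\one+\be_i)\leq n-\nu(m'-\be_i)=\gamma+o(1).$$
Here the first inequality holds because multiplication by $x_i$ strictly raises $\nu$, and the last equality follows from (A1). Distinct elements of $\Sigma$ differ by at least $1/Q'^2$. So this contradicts \eqref{eqDich} for $m=\one+\be_i$.
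\end{proof}

\begin{proof}[Proof of theorem \ref{theoMain}]
By lemma \ref{lemStart} we have $\nu(\xi)\geq1+\beta$ for some $\beta\geq\beta_1$. Lemma \ref{lemStep} and theorem \ref{theoKnown}, 1., give
$$\xi x^{\one}=df\wedge\eta+\omega'\qquad\text{with }\nu(\omega')\geq1+\beta+\beta_1/2.$$
By lemma \ref{lemInj}, 1., and after truncation, we can take $\eta$ polynomial with $\nu(\eta)\geq\beta$. Let $\Theta$ be the holomorphic vector field whose contraction with $dx_1\wedge\dots\wedge dx_n$ is $\eta$. Since $\nu_F(\one)\leq\varepsilon$, it raises each $\nu_F$ by at least $\beta-\varepsilon$. Moreover $\nu(\xi-\Theta f)\geq1+\beta+\beta_1/2-\varepsilon$. Consequently
$$\nu\big(g\circ\exp(-\Theta)-f\big)\geq1+\beta+\beta_1/4.$$
We replace $g$ by $g\circ\exp(-\Theta)$. This does not change $\psi$, so the step can be repeated.

After finitely many steps, $g-f$ lies in any prescribed power of the maximal ideal. By finite determinacy, $g\circ\Phi=f$ for some $\Phi$ which is so close to the identity that $\Phi^*-\id$ strictly raises all $\nu_F$. This proves the right equivalence. After this last change we have $g=f$ and $\delta=\psi$, so the final assertion of the theorem is lemma \ref{lemStart}, 1.
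\end{proof}

\section{Examples and remarks}\label{secExamples}

It remains to show that admissible polyhedra exist in abundance. We use Ekedahl's sieve \cite{Ek} in the following form. Let $Y$ be a closed subscheme of affine $r$-space over $\dZ$ whose generic fibre has codimension at least two. Then the upper density of the integral points which reduce into $Y$ modulo some prime greater than $P$ tends to $0$ as $P\to\infty$.

\begin{proof}[Proof of theorem \ref{theoMany}]
We may decrease $\varepsilon$. Approximate $\varrho$ by the minimum of finitely many rational linear forms with positive coefficients, and consider the polyhedron on which this minimum is at least $1$. Its normal fan subdivides the dual orthant without subdividing the boundary. By toric resolution it has a smooth projective refinement with the same property. Let $w_1,\dots,w_r$ be the primitive generators of the interior rays.

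The $d\in\dR^r$ for which $\Gamma(d)$ has the refined normal fan form an open cone, whose closure contains the support numbers of the original polyhedron. In a small open subcone $D$, condition (A1) holds, and (A2) holds for all large $d$. For integral $d\in D$ the vertices are integral, because the fan is smooth. The lattice distances of the facets are the $d_j$.

The facets are small. So we can choose two vertices $v,v'$ such that all edges issuing from them lie in $U$, and no facet meets both an edge at $v$ and an edge at $v'$. Let $l_1,\dots,l_n$ and $l_1',\dots,l'_n$ be the lattice lengths of these edges. They are integral linear forms in $d$, and the two groups involve disjoint sets of variables. The edges at $v$ and at $v'$ generate sublattices of index $l=\prod l_i$ and $l'=\prod l'_i$ respectively. Thus (A3) and (A4) follow from these congruence conditions:
\begin{enumerate}
\item No $d_j$ is divisible by $4$, and $l'$ is odd.
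\item An odd prime divides at most one $d_j$, and does not divide both $l$ and $l'$.
\end{enumerate}
They can be satisfied modulo $4$ and modulo each odd prime. Indeed, $l'_i=\langle w_j,v'\rangle-d_j$, where $j$ labels the facet which contains the far end of the edge but not $v'$. The point $v'$ depends only on the support numbers of the facets through it. So we can give all $d_j$ residues in $\{1,2\}$ in such a way that all $l'_i$ are invertible.

Condition 2.\ fails only where one of finitely many pairs of independent linear forms vanishes modulo the prime. Hence the product of the local densities converges to a positive number. The Chinese remainder theorem and Ekedahl's sieve finish the proof.
\end{proof}

In these examples the shape of $\Gamma$ stays in a compact set while its size $k$ tends to infinity. Each facet carries on the order of $k^{n-1}$ lattice points, and the Milnor number is of the order $k^n$. So theorem \ref{theoMain} applies to families whose face polynomials define arbitrary non-degenerate hypersurfaces of large degree in fixed toric varieties. It includes all special members of these families, whatever their automorphisms or Hodge classes may be.

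\medskip
\textbf{Remarks:} The marked Torelli conjecture \cite[conjecture 5.3]{He5} predicts that $\pm\delta$ is induced by a coordinate change on the whole Milnor lattice. For an admissible polyhedron, theorem \ref{theoMain} leaves only one thing to be shown: an automorphism of the Brieskorn lattice which is trivial on all eigenspaces of order greater than $Q'$ is trivial. We have not proved this.

One would also like to drop condition (A3). Its main role is to attribute the eigenvalues of large order to single facets. Without it, one would first have to show that an isomorphism of Brieskorn lattices cannot mix the contributions of different facets.

\begin{thebibliography}{He5}

\bibitem[AS]{AS} A.~Adolphson, S.~Sperber, \emph{On twisted de Rham cohomology}, Nagoya Math. J. \textbf{146} (1997), 55--81.

\bibitem[Br]{Br} E.~Brieskorn, \emph{Die Monodromie der isolierten Singularit\"aten von Hyperfl\"achen}, Manuscripta Math. \textbf{2} (1970), 103--161.

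\bibitem[BH]{BH} W.~Bruns, J.~Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem[Do]{Do} R.~Donagi, \emph{Generic Torelli for projective hypersurfaces}, Compositio Math. \textbf{50} (1983), 325--353.

\bibitem[Ek]{Ek} T.~Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem[GH]{GH} F.~Gauss, C.~Hertling, \emph{$\mu$-constant monodromy groups and Torelli results for the quadrangle singularities and the bimodal series}, J. Singul. \textbf{18} (2018), 119--214.

\bibitem[GS]{GS} V.~S. Grinberg, S.~V. Sevast'yanov, \emph{Value of the Steinitz constant}, Funct. Anal. Appl. \textbf{14} (1980), 125--126.

\bibitem[He1]{He1} C.~Hertling, \emph{Analytische Invarianten bei den unimodularen und bimodularen Hyperfl\"achensingularit\"aten}, Bonner Math. Schriften \textbf{250}, 1993.

\bibitem[He2]{He2} C.~Hertling, \emph{Brieskorn lattices and Torelli type theorems for cubics in $\mathbb P^3$ and for Brieskorn--Pham singularities with coprime exponents}, in: Singularities, Progr. Math. \textbf{162}, Birkh\"auser, 1998, 167--194.

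\bibitem[He3]{He3} C.~Hertling, \emph{Classifying spaces for polarized mixed Hodge structures and for Brieskorn lattices}, Compositio Math. \textbf{116} (1999), 1--37.

\bibitem[He4]{He4} C.~Hertling, \emph{Frobenius manifolds and moduli spaces for singularities}, Cambridge Tracts in Math. \textbf{151}, 2002.

\bibitem[He5]{He5} C.~Hertling, \emph{$\mu$-constant monodromy groups and marked singularities}, Ann. Inst. Fourier \textbf{61} (2011), 2643--2680.

\bibitem[HS]{HS} C.~Hertling, C.~Sevenheck, \emph{Limits of families of Brieskorn lattices and compactified classifying spaces}, Adv. Math. \textbf{223} (2010), 1155--1224; arXiv:0805.4777.

\bibitem[Ko]{Ko} A.~G. Kouchnirenko, \emph{Poly\`edres de Newton et nombres de Milnor}, Invent. Math. \textbf{32} (1976), 1--31.

\bibitem[Sa1]{Sa1} M.~Saito, \emph{Exponents and Newton polyhedra of isolated hypersurface singularities}, Math. Ann. \textbf{281} (1988), 411--417.

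\bibitem[Sa2]{Sa2} M.~Saito, \emph{On the structure of Brieskorn lattice}, Ann. Inst. Fourier \textbf{39} (1989), 27--72.

\bibitem[Sa3]{Sa3} M.~Saito, \emph{Period mapping via Brieskorn modules}, Bull. Soc. Math. France \textbf{119} (1991), 141--171.

\bibitem[VK]{VK} A.~N. Varchenko, A.~G. Khovanskii, \emph{Asymptotics of integrals over vanishing cycles and the Newton polyhedron}, Soviet Math. Dokl. \textbf{32} (1985), 122--127.

\end{thebibliography}

\end{document}
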